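\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\w}{\mathbf{w}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\e}{\epsilon_1}
\newcommand{\p}{\partial}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[2D $\phi^4$ kink]{Asymptotic stability of the $\phi^4$ kink in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
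We prove that the planar kink of the $\phi^4$ model is asymptotically stable in two space dimensions. The perturbation is smooth, compactly supported and small in a Sobolev norm, and no symmetry is imposed. The solution approaches a displaced kink at the rate $t^{-1/2}$. The displacement converges to a free one-dimensional wave, which in general leaves the kink permanently shifted. This settles the two-dimensional case left open by Cuccagna, who treated dimension three.

The main obstacle is that the translation mode, the internal mode and the threshold resonance have quadratic interactions of size $t^{-1/2}$, some of them resonant. Building on ideas of Dong, Guo and Li for the Klein--Gordon--Zakharov system, we transform a wave equation with source in divergence form, and we treat the nonlinearity as a perturbation of the mass.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

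\subsection{Model problem and main result}

The subject of this paper is the $\phi^4$ model on $\R^{1+2}$, the standard field theory for domain walls:
\begin{equation}\label{eq:phi4}
\p_t^2\phi-\p_x^2\phi-\p_y^2\phi=2\phi-2\phi^3 .
\end{equation}
It has the static solution $K(x)=\tanh x$, called the planar kink. We fix $R>0$ and prescribe data at $t_0=R+1$:
\begin{equation}\label{eq:ID}
(\phi,\p_t\phi)(t_0)=(K+f_0,f_1),
\end{equation}
where $f_0,f_1$ are real, smooth and supported in $\{x^2+y^2\le R^2\}$.

We write $K_h=K(\cdot-h)$, and $\la\cdot,\cdot\ra$ for the inner product of $L^2(\R_x)$. We also use $\la s\ra=(1+s^2)^{1/2}$ and $\tau_-=t-|y|$.

\begin{theorem}[Global existence and decay]\label{thm:1}
Let $R>0$ and $0<\delta\le10^{-3}$. There are $\epsilon_0,C>0$ with the following property. If
\[
\|f_0\|_{H^{24}}+\|f_1\|_{H^{23}}\le\epsilon\le\epsilon_0,
\]
then \eqref{eq:phi4}--\eqref{eq:ID} has a global smooth solution of the form
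\begin{equation}\label{eq:decomp}
\phi(t,x,y)=K(x-h(t,y))+v(t,x,y),\qquad \la v,K_h'\ra=0 .
\end{equation}
The functions $h,v$ vanish for $|y|\ge t-1$, and for all $t\ge t_0$, $y\in\R$,
\begin{gather}
\|v(t,\cdot,y)\|_{L^\infty_x}+\|v(t,\cdot,y)\|_{H^1_x}\le C\epsilon\,t^{-1/2},\label{eq:vdecay}\\
|h|\le C\epsilon,\qquad |\p_th|+|\p_yh|\le C\epsilon\la\tau_-\ra^{-1+\delta}.\label{eq:hdecay}
\end{gather}
\end{theorem}

\begin{remark}
The rate in \eqref{eq:vdecay} is that of the linearized equation, whose internal mode solves a Klein--Gordon equation in $(t,y)$. The hypotheses on the data are those of the three-dimensional theorem of Cuccagna \cite{Cu}.
\end{remark}

Our second result identifies the limit of the displacement.

\begin{theorem}[Scattering results]\label{thm:2}
In the setting of Theorem \ref{thm:1}, there are a number $h_\infty$ and continuous functions $h_\pm$ on $\R$, vanishing on $(-\infty,1]$ and tending to $h_\infty$ at $+\infty$, such that
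\begin{equation}\label{eq:scatter}
\lim_{t\to\infty}\ \sup_{y\in\R}\big|h(t,y)-h_+(t-y)-h_-(t+y)+h_\infty\big|=0 .
\end{equation}
In particular $\phi(t,\cdot,y)-K_{h_\infty}\to0$ in $H^1_x$ as $t-|y|\to\infty$. Moreover,
\begin{equation}\label{eq:shift}
h_\infty=-\frac38\iint f_1(x,y)\sech^2x\,dx\,dy+O(\epsilon^2).
\end{equation}
\end{theorem}

\begin{remark}
In three dimensions $\phi-K$ tends to zero uniformly \cite{Cu}. By \eqref{eq:shift}, this is false in two dimensions for all small nonzero multiples of data with $\iint f_1\sech^2x\ne0$.
\end{remark}

\subsection{Relevant results revisited}

On the line, orbital stability of the kink goes back to Henry--Perez--Wreszinski \cite{HPW}. For odd perturbations, Kowalczyk--Martel--Mu\~noz \cite{KMM} proved local asymptotic stability, and Delort--Masmoudi \cite{DM} obtained dispersive bounds on long time intervals. Oddness removes both the translation mode and the threshold resonance. For other models on the line we refer to \cite{KMMV}, to \cite{LS,CL} on the sine-Gordon equation, and to the recent papers \cite{CDKP,CLY}, which allow an internal mode and apply to certain modifications of the $\phi^4$ potential.

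The closest earlier result is that of Cuccagna \cite{Cu}, who proved asymptotic stability of the planar $\phi^4$ kink in $\R^{1+3}$. Immediately after his Theorem 1.1 he records dimensions two and one as open. To our knowledge, the two-dimensional case has not been resolved since. We adopt his use of hyperbolic coordinates in the variables tangent to the wall, a method which goes back to Klainerman \cite{Kl} and Delort \cite{De}.

After modulation, \eqref{eq:phi4} becomes a wave--Klein--Gordon system. Dong--Guo--Li \cite{DGL} determined the long-time behavior of another such system, the Klein--Gordon--Zakharov system in $\R^{1+2}$. Zhao \cite{Zh} treated a system on the line with a $Q_{01}$ null coupling. Our system contains infinitely many masses and has quadratic resonances. One of them, the decay of the internal mode into two translation waves, was studied in the physics literature as a parametric instability \cite{BJQU}.

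\subsection{Key ingredients and structure of proof}

We start from the two main ideas of \cite{DGL}.

\medskip\noindent\textbf{Main idea 1: Transforming a source in divergence form.}
In \cite{DGL}, a quadratic change of the wave unknown removes a slowly decaying source of this type. Here, conservation of momentum puts the wave equation for $h$ in divergence form. Subtracting the integrals of a quadratic current along null lines then leaves an exact free wave. This controls $h$ itself, and it leads to \eqref{eq:shift}.

\medskip\noindent\textbf{Main idea 2: The nonlinearity as a perturbation of the mass.}
As in \cite{DGL}, we keep the slowly decaying terms inside the energy. For the solution, this gives sharp decay from a modest control of its boosts. For the linearized equation, the perturbed mass is a symmetric operator. In the particle number norm $H^{1/2}\times H^{-1/2}$, only the terms which create or destroy pairs of quanta survive. All resonances of difference type disappear.

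\medskip\noindent\textbf{Other useful ideas.}
We flatten the linearized operator by a Darboux transformation, as in \cite{KMMV,LS}. We use normal forms \cite{Sh}, paralinearization \cite{Bo}, and the good unknown of \cite{Al89}.

Let $\tau$ be the hyperbolic time, $k$ the frequency dual to the rapidity, and $\eta=k/\tau$. The proof has three steps.

\textbf{Step 1: High frequencies, $|\eta|\ge\eta_*$.}
Since $\eta$ decreases in time, each $k$ crosses the parametric resonance $2|\eta|=\sqrt3$ only once. A ghost weight in frequency, in the spirit of \cite{Al01,BM}, absorbs this crossing at the cost of a small power of $k$. It follows that the high frequencies are negligible.

\textbf{Step 2: Low frequencies.}
Near the wall, the radiation is a multiple of the threshold resonance plus a term controlled by local smoothing. We regard the amplitude of the resonance as one more oscillator. The reflection symmetry of the equation then excludes all quadratic resonances among the oscillators. The Fermi golden rule is not used.

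\textbf{Step 3: Scattering.}
A virial functional of the type used in \cite{KMM}, placed at distance $\tau^{3/4}$ from the wall, shows that the radiated momentum converges.

\subsection{Comparison with other spacetime dimensions}

In $\R^{1+d}$, the internal mode decays linearly like $t^{-(d-1)/2}$. For $d\ge4$ this is integrable. For $d=3$, direct energy estimates lose a factor $t^{C\epsilon}$. For $d=2$ they lose $\exp(C\epsilon\sqrt t)$, so the oscillations of the quadratic terms must be used even at top order. For $d=1$ there is no linear decay, and our method does not apply.

\subsection{Perspectives}

We do not describe the asymptotic profile of $v$. Radiation damping suggests that the internal mode decays faster than \eqref{eq:vdecay} by a factor $(\log t)^{-1/2}$. We do not prove this, and we do not treat data without compact support.

\subsection{Organisation}

Section \ref{sec:pre} sets up the system and states the linear and bilinear tools. Sections \ref{sec:high} and \ref{sec:low} treat the two frequency regions and prove Theorem \ref{thm:1}. Section \ref{sec:scat} proves Theorem \ref{thm:2}. Three lemmas are proved in the appendix.

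\section{Preliminaries}\label{sec:pre}

\subsection{Hyperbolic setting}

The function $\phi-K$ solves a defocusing cubic wave equation with lower order terms. Its energy grows at most exponentially, so the solution is global and smooth. It is supported in $\{x^2+y^2\le(t-1)^2\}$. We set
\[
t=\tau\cosh\chi,\qquad y=\tau\sinh\chi,\qquad\sigma=\log\tau .
\]
On the support we have
\begin{equation}\label{eq:support}
\tau_-=\tau e^{-|\chi|}\ge1,\qquad|x|\le\tau .
\end{equation}
We use the notation
\begin{gather*}
\Box=\p_t^2-\p_y^2=\p_\tau^2+\tau^{-1}\p_\tau-\tau^{-2}\p_\chi^2,\qquad Q_0(f,g)=f_\tau g_\tau-\tau^{-2}f_\chi g_\chi,\\
\p=(\p_\tau,\tau^{-1}\p_\chi),\qquad \p_\pm=\p_\sigma\pm\p_\chi=(t\pm y)(\p_t\pm\p_y).
\end{gather*}
The variables dual to $x,\chi$ are $\xi,k$, and $\eta=k/\tau$. We identify symbols with Fourier multipliers. Thus
\begin{equation}\label{eq:conj}
\tau^{1/2}\Box f=\big(\p_\tau^2+\eta^2+\tfrac1{4\tau^2}\big)(\tau^{1/2}f).
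\end{equation}

\subsection{Basics in Fourier analysis}

Let $L^2_r$ be the space with norm $\|\la x\ra^rf\|_{L^2_x}$. A linear or bilinear map is \emph{localized} if, for every $r$, it is bounded from $L^2_{-r}$ in each argument to $L^2_r$. Its arguments and values may also be scalars. Put
\[
\kappa_\pm=\tfrac12(1\pm K),\qquad\rho=\tfrac12K',\qquad\m=\p_x(1+\p_x)^{-1}.
\]
A multiplier $n(\xi)$ which is bounded with all its derivatives acts on every $L^2_r$. The commutator $[n,\kappa_\pm]$ is localized as soon as the derivatives of $n$ of positive order are bounded. Indeed, its Fourier kernel is a multiple of $\hat\rho(\xi-\xi')\frac{n(\xi)-n(\xi')}{\xi-\xi'}$.

Fix $N=16$. For functions of $\chi$ with values in a Hilbert space $X$, let
\[
\nn f_X=\|f\|_{L^\infty_\chi X}+\tau^{-\delta}\|f\|_{H^N_\chi X}.
\]
We omit $X$ when it is clear; for functions of $x$ the default is $L^2$. Moser's inequality holds for Hilbert-valued functions. It gives $\nn{F(f)}\lesssim\nn f$ when $\nn f\le1$, $F$ has bounded derivatives, and $F(0)=0$. By homogeneity, bounded multilinear maps which depend smoothly on a function $h$ with $\nn h\le1$ are bounded for $\nn\cdot$.

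Let $m_h(\eta_1,\eta_2)$ be a family of bounded bilinear maps, smooth in $(h,\eta_1,\eta_2)$ and compactly supported in $(\eta_1,\eta_2)$. Write $m_h=\int\check m_h(s)e^{i(s_1\eta_1+s_2\eta_2)}ds$ and define
\[
m_h[f,g](\chi)=\int\check m_{h(\chi)}(s)\big(f(\chi+s_1/\tau),g(\chi+s_2/\tau)\big)\,ds .
\]

\begin{lemma}\label{lem:mult}
Suppose $\nn h+\nn{\tau^{-1/2}h_\chi}\lesssim1$. Then $\nn{m_h[f,g]}\lesssim\nn f\,\nn g$. If $n(\eta)$ is smooth, operator-valued and compactly supported, then
\[
\nn{n(m_h[f,g])-(n(\eta_1+\eta_2)m_h)[f,g]}_X\lesssim\tau^{-1/2}\nn f\,\nn g
\]
for any $X$ in which $\p_hm_h$ takes its values and on which $n$ acts. The same holds for linear maps.
\end{lemma}
\begin{proof}
Translations in $\chi$ preserve $\nn\cdot$, which gives the first bound. For the second, write $n$ as an average of translations and use $\nn{h(\cdot+s/\tau)-h}\lesssim|s|\tau^{-1/2}$.
\end{proof}

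\subsection{Structure of the equations}

The linearized operator is $L=-\p_x^2+6K^2-2$. Let $M=\|K'\|_{L^2}^2=4/3$, and let $Y_0,Y$ be the $L^2$-normalized multiples of $K'$ and $K\sech x$. With $\Pi=((4-\p_x^2)(1-\p_x^2))^{-1/2}$, define
\[
J^c=(\p_x^2-3K\p_x+3K^2-1)\Pi,\qquad J^\pm=(\p_x^2\mp3\p_x+2)\Pi .
\]
For $q=(a,u)\in\mathcal H^s:=\R\oplus H^s_x$, put
\begin{gather*}
Jq=aY+J^cu,\qquad \U(b,q)=bY_0+Jq,\\
B^2=\operatorname{diag}(3,4-\p_x^2),\qquad\mathbf B^2=\operatorname{diag}(0,B^2).
\end{gather*}
A subscript $h$ on a function or an operator denotes its translate by $h$ in $x$.

\begin{lemma}\label{lem:darboux}
The map $\U:\R\oplus\mathcal H^s\to H^s$ is unitary for $s=0$ and an isomorphism for $s=1$, and $L\U=\U\mathbf B^2$. The operators $\p_x^l\Pi$, $l\le2$, are convolutions with finite measures.
\end{lemma}

By their formulas, $\p_h\U_h$ and $\kappa_\pm(J^c-J^\pm)$ are localized and gain one derivative. Since $K=\kappa_+-\kappa_-$, we obtain, modulo a localized bilinear map of $(f,g)$,
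\begin{equation}\label{eq:far}
(J^c)^*\big(K\,J^cB^{-1}f\cdot J^cg\big)\equiv\sum_\pm\pm\kappa_\pm(J^\pm)^*\big(J^\pm B^{-1}f\cdot J^\pm g\big).
\end{equation}

While $\phi-K$ is small in $H^1_x$, the implicit function theorem gives a unique small $h$ satisfying \eqref{eq:decomp}. Then $v=J_hq$. Write $\q=(h,q)$ and $\phi=\Phi(\q):=K_h+J_hq$. For every small smooth $\q$, the chain rule gives
\begin{equation}\label{eq:chain}
\Box\Phi-\p_x^2\Phi+2\Phi^3-2\Phi=D\Phi(\q)\big(\Box\q+\mathbf B^2\q-\mathcal F(\q,\p\q)\big),
\end{equation}
where
\begin{multline}\label{eq:F}
\mathcal F=-D\Phi(\q)^{-1}\big(6K_hv^2+2v^3+2\,\p_hJ_h\,Q_0(h,q)\\
+Q_0(h,h)(K_h''+\p_h^2J_h\,q)\big).
\end{multline}
Here $D\Phi(\q)^{-1}$ equals $(-M^{-1}\la\cdot,K_h'\ra,J_h^*)$ plus a localized operator of size $O(q)$. Our main unknown is
\[
\w=(h,\tau^{1/2}q,\tau^{1/2}\p h,\tau^{1/2}\p q)\in\R\times\mathcal H^1\times\R^2\times(\mathcal H^0)^2 .
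\]
Note that $\tau\mathcal F=G(\w)$, where $G$ takes values in $\R\oplus\mathcal H^0$ and is smooth near $0$, uniformly in $\tau$.

Let $\eta_*>0$ be small. Let $\vartheta(\eta)\in[0,1]$ be a fixed smooth even function of $\eta/\eta_*$, equal to $1$ for $|\eta|\le\eta_*$ and to $0$ for $|\eta|\ge2\eta_*$. Set $\tilde q=\tau^{1/2}q$, $\Omega=(B^2+\eta^2\vartheta)^{1/2}$ and
\[
z_\pm=\tau^{-1/2}\p_\pm h,\qquad Z=(Z_a,Z_u)=(\p_\tau-i\Omega)\tilde q .
\]
Lemma \ref{lem:mult} applies with $n=\Omega-B$. With $\mathcal F=(\mathcal F^h,\mathcal F^q)$, the system reads
\begin{equation}\label{eq:system}
\begin{aligned}
(\p_\tau\mp i\eta+\tfrac1{2\tau})z_\pm&=\tau^{1/2}\mathcal F^h,\\
(\p_\tau+i\Omega)Z&=\tau^{1/2}\mathcal F^q+\ell,
\end{aligned}
\qquad
\ell=-\big(i\p_\tau\Omega+\tfrac1{4\tau^2}+\eta^2(1-\vartheta)\big)\tilde q .
\end{equation}
Both $\Omega-B$ and the multiplier in $\ell$ are $O(\tau^{-2}\la k\ra^2)$ on every $L^2_r$.

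\subsection{Estimates for Klein--Gordon}

\begin{lemma}[Linear estimates]\label{lem:linear}
Let $\omega(\tau)=(\xi^2+m(\tau)^2)^{1/2}$ with $4\le m(\tau)^2\le5$, and let $S=\exp(-i\int_s^\tau\omega)$. With absolute constants,
\begin{equation}\label{eq:kernel}
\begin{gathered}
\|B^{-2}S\|_{L^1\to L^\infty}+\|S\|_{L^2_2\to L^2_{-2}}\lesssim\la\tau-s\ra^{-1/2},\\
\|\m S\|_{L^2_2\to L^2_{-2}}\lesssim\la\tau-s\ra^{-3/2}.
\end{gathered}
\end{equation}
If $(\p_\tau+i\omega)f=\m F_0+F_1+F_2$ on an interval starting at $\tau_0$, then
\begin{multline}\label{eq:strich}
\|f\|_{L^\infty L^2}+\|\omega^{-1}f\|_{L^4L^\infty}+\|\m f\|_{L^2L^2_{-2}}\\
\lesssim\|f(\tau_0)\|_{L^2}+\|F_0\|_{L^2L^2_2}+\|F_1\|_{(L^{4/3}\cap L^2)L^2_2}+\|F_2\|_{L^1L^2}.
\end{multline}
\end{lemma}

\begin{lemma}[Bilinear estimates]\label{lem:bilinear}
\emph{(i)} Let $\xi_1+\xi_2+\xi_3=0$ and $\omega_j=(\xi_j^2+m_j^2)^{1/2}$. Let $\iota,\iota'\in\{\pm1\}$. Suppose either that all $m_j^2\in[4,5]$, or that $m_1=m_2\ge m_3=2$ and $\iota=1$. Then $(\omega_1+\iota\omega_2+\iota'\omega_3)^{-1}$ and all its derivatives in $\xi_j$ and $\log m_j$ are $O(m_1^{-2}\min(\omega_1,\omega_2))$.

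\emph{(ii)} Suppose a symbol $b(\xi_1,\xi_2)$ and all its derivatives are $O(\la\xi_1\ra^{-1})$. Then the associated bilinear operator maps $L^2_{r_1}\times L^2_{r_2}$ to $L^2_{r_1+r_2}$ for all $r_1,r_2\in\R$, and it maps $L^2\times L^2$ to $L^1$.
\end{lemma}

\section{Global estimates: the high frequency region}\label{sec:high}

We measure the radiation by
\[
\mathfrak s=\tau^{-\delta}\sup_x\|\Omega^{-1}Z_u\|_{H^N_\chi},\qquad
\mathfrak l=\nn{\m Z_u}_{L^2_{-2}},\qquad
\mathfrak b=\|Z_u\|_{L^\infty_\chi L^2_{-4}} .
\]
Let $\e=C_1\epsilon$ and $I_T=[T,2T]\cap[\tau_0,\tau_1)$. Our bootstrap assumptions, for $\tau\in[\tau_0,\tau_1)$ and $T\ge\tau_0$, are
\begin{gather}
\nn\w\le\e,\label{eq:B1}\\
\|\mathfrak s\|_{L^4(I_T)}+\|\mathfrak l\|_{L^2(I_T)}\le\e,\label{eq:B2}\\
\int_{I_T}\tau^{-1/2}\mathfrak b\,d\tau\le\e\log T.\label{eq:B3}
\end{gather}

The parameters are chosen in this order: $\eta_*$ small, $\tau_0\ge t_0$ large, $C_1$ large, $\epsilon$ small. Until the bootstrap is closed, implicit constants may depend on $\delta$ and $\eta_*$, but not on $\tau_0$, $C_1$ or $\epsilon$. We write $C_0$ for absolute constants, and $\epsilon'$ for quantities of the form $C(\tau_0)\epsilon$. Thus we may assume $\epsilon'\ll\e$.

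The part of the support with $\tau\le\tau_0$ lies in $\{t\le(\tau_0^2+1)/2\}$. There, the local theory bounds the derivatives of $\phi-K$ of order at most $22$ by $\epsilon'$. Hence
\begin{equation}\label{eq:data}
\|\w(\tau_0)\|_{H^{N+4}_\chi}\le\epsilon'.
\end{equation}

\subsection{Energy estimates for the linearized equation}

In this section $\|\cdot\|$ is the $L^2$ norm in all variables other than $\tau$, or an operator norm. Put $A=16^{17}/\eta_*$. We fix a frequency $\Lambda$ and consider times $\tau\le A\Lambda$. In particular $\Lambda$ is large.

Choose a smooth even function $\tilde k(k)\simeq\Lambda$ with $|\p_k^l\tilde k|\lesssim\Lambda^{1-l}$. We take it equal to $(k^2+\frac14)^{1/2}$ for $\Lambda/4\le|k|\le4\Lambda$, and constant for $|k|\ge8\Lambda$. Set
\[
\lambda=\tilde k/\tau\simeq\Lambda/\tau\gtrsim1,\qquad\|\zeta\|_{\rm en}=\|\zeta_\tau\|+\|\lambda\zeta\|+\|\zeta_x\| .
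\]

\begin{proposition}\label{prop:lin}
Let $\zeta$ be a real solution of $\zeta_{\tau\tau}+(\lambda^2-\p_x^2+6\phi^2-2)\zeta=f$. For $\tau\le A\Lambda$,
\[
\|\zeta(\tau)\|_{\rm en}\lesssim\Lambda^{3/4+2\delta}\mathcal I,\qquad
\mathcal I:=\|\zeta(\tau_0)\|_{\rm en}+\int_{\tau_0}^\tau s^{-1/2}\|f(s)\|\,ds .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: The particle number norm.}
Put $\psi=\U_h^*\zeta$, $\pi=\U_h^*\zeta_\tau$ and $\Theta=(\lambda^2+\mathbf B^2)^{1/2}$. Then
\[
\psi_\tau=\pi-\Gamma\psi,\qquad\pi_\tau=-\Gamma\pi-(\Theta^2+\mathcal V)\psi+\U_h^*f .
\]
Here $\Gamma=\U_h^*\p_\tau\U_h$ is skew-symmetric, and the perturbation of the mass
\[
\mathcal V=\U_h^*[\lambda^2,\U_h]+\U_h^*(12K_hv+6v^2)\U_h
\]
is symmetric. Let $\mathcal G=\Theta^{-1/2}\Gamma\Theta^{1/2}$ and $\mathcal W=\Theta^{-1/2}\mathcal V\Theta^{-1/2}$. Since $\p_h\U_h$ gains a derivative, \eqref{eq:B1} gives $\|\mathcal G\|+\|\mathcal W\|\lesssim\e\tau^{-1/2}$. The unknown $X=\Theta^{-1/2}\pi-i\Theta^{1/2}\psi$ satisfies
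\begin{multline}\label{eq:X}
(\p_\tau+i\Theta)X=-\frac{\p_\tau\Theta}{2\Theta}\bar X+\tfrac12(\mathcal G^*-\mathcal G-i\mathcal W)X\\
-\tfrac12(\mathcal G^*+\mathcal G-i\mathcal W)\bar X+\Theta^{-1/2}\U_h^*f .
\end{multline}
The operator acting on $X$ on the right is skew-adjoint, so it does not change $\|X\|$. Also $\|\p_\tau\Theta/\Theta\|\le1/\tau$.

\textbf{Step 2: The weight.}
Define
\[
d=2\tilde k-\sqrt3\,\tau+i\Lambda^{1/2},\qquad\nu=|d|^{-1},\qquad
\mu=\exp\big(\delta\operatorname{arsinh}(\Lambda^{-1/2}\re d)\big).
\]
Then $\nu\le\Lambda^{-1/2}\lesssim\tau^{-1/2}$, $\p_\tau\mu=-\sqrt3\,\delta\nu\mu$, and $\Lambda^{-\delta/2}\lesssim\mu\lesssim\Lambda^{\delta/2}$.

Let $n$ be $\mu$ or $\nu^{1/2}$. We have $|\p_kn|\lesssim\nu n$. The ratios $n(k)/n(k')$ and $\nu(k)/\nu(k')$ are $O(\la k-k'\ra)$. Hence
\[
|n(k)/n(k')-1|\lesssim\nu(k)^{1/2}\nu(k')^{1/2}\la k-k'\ra^3 .
\]
For an operator $\mathcal T$ with Fourier kernel $\mathcal T(k,k')$, put
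\[
\|\mathcal T\|_*=\int\la l\ra^3\sup_k\|\mathcal T(k+l,k)\|\,dl .
\]
Schur's test gives $n\mathcal Tn^{-1}=\mathcal T+\nu^{1/2}O(\|\mathcal T\|_*)\nu^{1/2}$. In particular,
\begin{equation}\label{eq:nu}
\|\nu^{1/2}\mathcal Tg\|\lesssim\big(\|\mathcal T\|+\tau^{-1/2}\|\mathcal T\|_*\big)\|\nu^{1/2}g\| .
\end{equation}
The coefficients of $\mathcal G,\mathcal W$ are smooth functions of $\w$, which vanishes for $|\chi|>\log\tau$. So the norms $\|\cdot\|_*$ of $\mathcal G$, $\mathcal G^*$ and $\mathcal W$ are $O(\e\tau^{-1/2+5\delta})$.

From now on $X$ stands for $\mu X$. This adds $-\sqrt3\,\delta\nu X+\nu^{1/2}O(\e)\nu^{1/2}X$ to the right side of \eqref{eq:X}. The forcing term now has norm $F\lesssim\Lambda^{\delta/2}\|f\|$. Let $(\cdot,\cdot)$ be the \emph{bilinear} $L^2$ pairing, and let $\mathcal S=-i\mathcal W-2\mathcal G$. We obtain
\begin{equation}\label{eq:number}
\p_\tau\|X\|^2+2\delta\|\nu^{1/2}X\|^2\le\tau^{-1}\|X\|^2+\re(\mathcal SX,X)+2F\|X\| .
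\end{equation}
By \eqref{eq:nu}, we also have $(\p_\tau+i\Theta)X=X^\sharp+O(F)$, where
\begin{equation}\label{eq:sharp}
\|X^\sharp\|\lesssim\tau^{-1/2}\|X\|,\qquad\|\nu^{1/2}X^\sharp\|\lesssim\tau^{-1/2}\|\nu^{1/2}X\| .
\end{equation}

\textbf{Step 3: Nonresonant terms.}
Consider symbols $\mathsf a(\chi,k)$ with values in the operators on $\mathbb C^2\oplus L^2_x$, independent of $k$ for $|k|\ge8\Lambda$. Let
\[
[\mathsf a]=\sup_{\chi,k}\max_{l\le3}\|(\Lambda\p_k)^l\mathsf a\| ,
\]
and let $\Op(\mathsf a)$ be the standard quantization. Up to a multiplication operator, its kernel is $O([\mathsf a]\Lambda\la\Lambda(\chi-\chi')\ra^{-3})$. Hence $\|\Op(\mathsf a)\|\lesssim[\mathsf a]$, with no derivative in $\chi$. For a symbol $n(k)$, the same kernel bound gives
\begin{equation}\label{eq:comp}
\|n\Op(\mathsf a)-\Op(n\mathsf a)\|\lesssim\Lambda^{-1}[n-n(\infty)]\,[\p_\chi\mathsf a].
\end{equation}

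By Taylor's formula, $\U_h^*[\lambda^2,\U_h]$ has the symbol $-i\p_k(\lambda^2)\,h_\chi\,\U_h^*\p_h\U_h$, up to an operator of norm $O(\e\tau^{-2+\delta})$. The term $6v^2$ is $O(\e^2/\tau)$. Also $\tilde q=-B^{-1}\im Z+O(\e/\tau)$ in $L^\infty_\chi\mathcal H^1$. Using \eqref{eq:comp} and \eqref{eq:far}, we find
\begin{equation}\label{eq:S}
\mathcal S=\tau^{-1/2}\Op\Big(\sum_{g}g\,\mathsf s_g+\mathsf s_{\rm far}\Big)+O(\gamma),\qquad
\gamma:=\frac\e\tau+\frac{\tau^{1/2}}\Lambda\,\mathfrak b .
\end{equation}
Here $g$ runs over $z_+,z_-,Z_a,\bar Z_a$. The symbols $\mathsf s_g(h,\tau,k)$ are bounded, together with their derivatives $\p_h$, $\tau\p_\tau$, $\Lambda\p_k$. The symbol $\mathsf s_{\rm far}$ acts only on the last component of $X=(X_0,X_a,X_u)$:
\[
\mathsf s_{\rm far}X=12i\sum_\pm\pm\kappa_{\pm,h}\Theta^{-1/2}(J^\pm)^*\big(J^\pm B^{-1}\im Z_u\cdot J^\pm\Theta^{-1/2}X_u\big).
\]
The second term in $\gamma$ accounts for the localized terms containing $Z_u$. In them, the two factors $\Theta^{-1/2}$ gain $\tau/\Lambda$.

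By \eqref{eq:system}, the following hold in $L^\infty_\chi$:
\[
\p_\tau g=i\varpi_gg+O(\e\tau^{-1/2}),\qquad(\p_\tau+iB)Z_u=O(\e\tau^{-1/2}).
\]
Here $\varpi_g=0,0,-\sqrt3,\sqrt3$ for $g=z_+,z_-,Z_a,\bar Z_a$.

The $(0,0)$ entry of $\mathsf s_{\bar Z_a}$ is $c\lambda^{-1}$, with $c$ constant. We remove this entry and treat it in Step 4. For what remains, set
\[
\mathsf r_g=i\int_0^\infty e^{s\varpi_g}e^{-s\Theta}\,\mathsf s_g\,e^{-s\Theta}\,ds .
\]
We have $\Theta\ge\lambda$, and $\Theta\ge\sqrt3$ on the last two components. So the integrand is $O(e^{-s\lambda})$. Hence $\mathsf r_g$ obeys the same bounds as $\mathsf s_g$, and
\[
i(\varpi_g\mathsf r_g-\Theta\mathsf r_g-\mathsf r_g\Theta)=\mathsf s_g .
\]

In $\mathsf s_{\rm far}$, we write $\im Z_u$ in terms of $Z_u$ and $\bar Z_u$. We define $\mathsf r_{\rm far}$ by dividing the bilinear symbols to the right of $\kappa_{\pm,h}$ by
\[
-i\big(\Theta(\xi_1+\xi_2)+\Theta(\xi_2)+\iota B(\xi_1)\big),
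\]
with $\iota=1$ for $Z_u$ and $\iota=-1$ for $\bar Z_u$. By the second case of Lemma \ref{lem:bilinear}(i), the new symbols and their derivatives are $O(\lambda^{-2}\la\xi_1\ra^{-1})$. By part (ii), $[\mathsf r_{\rm far}]\lesssim\e$. For the same reason, the term containing the localized commutator $[\Theta,\kappa_{\pm,h}]$ is $O(\lambda^{-2}\mathfrak b)$.

Let $\mathsf r=\tau^{-1/2}(\sum_gg\,\mathsf r_g+\mathsf r_{\rm far})$ and $\mathcal R=\Op(\mathsf r)$. Then
\[
[\mathsf r]\lesssim\e\tau^{-1/2},\qquad[\p_\chi\mathsf r]\lesssim\e\tau^{-1/2+\delta}.
\]
By \eqref{eq:comp}, $\Theta\mathcal R-\Op(\Theta\mathsf r)=O(\e\tau^{-3/2+\delta})$. Since $|h_\tau|\lesssim\tau^{-1/2}$, we conclude that
\[
\p_\tau\mathcal R-i(\Theta\mathcal R+\mathcal R\Theta)=\mathcal S-c\,\tau^{-1/2}\bar Z_a\lambda^{-1}P_0+O(\gamma),
\]
where $P_0X=(X_0,0,0)$. Together with \eqref{eq:sharp}, this gives
\begin{equation}\label{eq:R}
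\p_\tau(\mathcal RX,X)=(\mathcal SX,X)-c\,\mathcal P+O\big(\gamma\|X\|^2+F\|X\|\big),
\end{equation}
where $\mathcal P=\tau^{-1/2}(\bar Z_aX_0,\lambda^{-1}X_0)$.

\textbf{Step 4: The parametric resonance.}
Put
\[
\mathcal Z=i\tau^{1/2}\big(\bar Z_aX_0,(\lambda d)^{-1}X_0\big).
\]
Then $|\mathcal Z|\lesssim\e\|X\|^2$. We claim that
\begin{equation}\label{eq:LZ}
\p_\tau\mathcal Z=\mathcal P+O\big(\e\|\nu^{1/2}X\|^2+F\|X\|\big).
\end{equation}
We estimate each error by $|(g_1,d^{-1}g_2)|\le\|\nu^{1/2}g_1\|\|\nu^{1/2}g_2\|$ and \eqref{eq:nu}. There are four kinds.
\begin{itemize}
\item A derivative on $\tau^{1/2}(\lambda d)^{-1}$ gains $\tau^{-1}+\nu\lesssim\tau^{-1/2}$.
\item The terms with $X^\sharp$ gain $\tau^{-1/2}$, by \eqref{eq:sharp}.
\item Multiplication by $(\p_\tau-i\sqrt3)\bar Z_a$ has $\|\cdot\|\lesssim\e\tau^{-1/2}$ and $\|\cdot\|_*\lesssim\e$.
\item Moving $\lambda$ from the first $X_0$ to the second produces $[\lambda,\bar Z_a]$, which has $\|\cdot\|_*\lesssim\e\tau^{-1+\delta}$.
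\end{itemize}
All four are acceptable. Since $\tau(2\lambda-\sqrt3)=\re d$, what remains is
\[
\tau^{-1/2}\Big(\bar Z_aX_0,\frac{\re d}{\lambda d}X_0\Big)
=\mathcal P-i\tau^{-1/2}\Lambda^{1/2}\big(\bar Z_aX_0,(\lambda d)^{-1}X_0\big).
\]
As $\tau^{-1/2}\Lambda^{1/2}\lambda^{-1}\lesssim1$, this proves \eqref{eq:LZ}.

\textbf{Step 5: Conclusion.}
Let
\[
\mathcal N=\|X\|^2-\re(\mathcal RX,X)-\re(c\mathcal Z)=(1+O(\e))\|X\|^2 .
\]
The error $\e\|\nu^{1/2}X\|^2$ in \eqref{eq:LZ} is absorbed by the left side of \eqref{eq:number}. With \eqref{eq:R} we get
\[
\p_\tau\mathcal N\le(\tau^{-1}+C\gamma)\mathcal N+CF\mathcal N^{1/2}.
\]
Summing \eqref{eq:B3} over dyadic $T\le A\Lambda$ gives $\int\gamma\,d\tau\lesssim\e\log\Lambda$. We apply Gronwall's inequality and remove the weight $\mu$. For small $\e$, this yields
\[
\|\zeta(\tau)\|_{L^2_\chi H^{1/2}_x}\lesssim\Lambda^{1/2+2\delta}\mathcal I .
\]

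Finally, we keep the whole potential inside the energy:
\[
E=\|\zeta_\tau\|^2+\|\lambda\zeta\|^2+\|\zeta_x\|^2+\iint(6\phi^2-2)\zeta^2\,dx\,d\chi .
\]
Since $L_h\ge0$, $\lambda\gtrsim1$ and $v$ is small, $E\simeq\|\zeta\|^2_{\rm en}$. By the embedding $H^{1/2}_x\subset L^4_x$,
\[
\p_\tau E\le12\iint\phi\phi_\tau\zeta^2+2\|f\|\|\zeta_\tau\|
\lesssim\tau^{-1/2}\|\zeta\|_{L^2_\chi H^{1/2}_x}^2+\|f\|E^{1/2}.
\]
Integration over $\tau\le A\Lambda$ completes the proof.
\end{proof}

\subsection{Refined bounds}

\begin{proposition}[High frequencies are negligible]\label{prop:high}
We have
\[
\big\|\la\eta\ra\mathbf 1_{|\eta|\ge\eta_*}\w\big\|_{H^N_\chi}\lesssim\e\tau^{-3}.
\]
\end{proposition}

\begin{proof}
Let $P_\Lambda$ be the Littlewood--Paley projection to $\Lambda/2\le|k|\le2\Lambda$. We prove by induction on $n=0,\dots,16$ that
\begin{equation}\label{eq:ind}
\|P_\Lambda\w(\tau)\|\lesssim\e\Lambda^{-N+\delta-n/5}\qquad\text{for }\tau\le16^{-n}A\Lambda .
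\end{equation}
The case $n=0$ follows from \eqref{eq:B1}. The case $n=16$ gives the proposition after summing over $\Lambda\ge\eta_*\tau/2$.

Consider the good unknown $\zeta=\tau^{1/2}D\Phi(\q)P_\Lambda\q$. By Lemma \ref{lem:darboux} and $\lambda\gtrsim1$, we have $\|\zeta\|_{\rm en}\simeq\|P_\Lambda\w\|$. We differentiate \eqref{eq:chain} at the solution in the direction $P_\Lambda\q$, and use \eqref{eq:conj}. This shows that $\zeta$ solves the equation of Proposition \ref{prop:lin}, with
\[
f=\tau^{-1/2}D\Phi(\q)\big(P_\Lambda G(\w)-DG(\w)P_\Lambda\w\big)+\tau^{-2}\big(\tilde k^2-k^2-\tfrac14\big)\zeta .
\]
Only frequencies $|k|\ge\Lambda/4$ of $D\Phi(\q)$ contribute to the last term. It is therefore $O(\tau^{-2}\Lambda^{-1}\|P_\Lambda\w\|)$.

For the first term, split $\w=\w_0+\w_1$ with $\w_0=P_{\le\Lambda^{3/4}}\w$. By \eqref{eq:B1}, $\|\w_1\|_{L^\infty_\chi}\|\w_1\|\lesssim\e^2\Lambda^{-N-5}$. Taylor's formula gives
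\[
P_\Lambda G(\w)-DG(\w)P_\Lambda\w=P_\Lambda G(\w_0)+[P_\Lambda,DG(\w_0)]\w_1+O(\e^2\Lambda^{-N-5}).
\]
Each $\chi$-derivative of $G(\w_0)$ or $DG(\w_0)$ costs at most $\Lambda^{3/4}$. So $P_\Lambda G(\w_0)$ and the contribution of $P_{<\Lambda/8}\w_1$ are $O(\e\Lambda^{-N-5})$. Moreover, the commutator has norm $O(\Lambda^{-1}\|\p_\chi\w_0\|_{L^\infty_\chi})$. Hence
\[
\|f\|\lesssim\tau^{-1/2}\big(\Lambda^{-1+\delta}\|P_{\ge\Lambda/8}\w\|+\e\Lambda^{-N-5}\big).
\]

For $\tau\le16^{-n-1}A\Lambda$, the hypothesis \eqref{eq:ind} applies to $P_{\ge\Lambda/8}\w$. Proposition \ref{prop:lin} and \eqref{eq:data} give
\[
\|P_\Lambda\w\|\lesssim\e\Lambda^{3/4+2\delta}\big(\Lambda^{-N-4}+\Lambda^{-1+\delta}\Lambda^{-N+\delta-n/5}\log\Lambda\big).
\]
For $n\le15$, this implies \eqref{eq:ind} with $n+1$ in place of $n$.
\end{proof}

\section{Global estimates: the low frequency region}\label{sec:low}

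We have $\|\p_\tau\Omega\|\le C_0\eta_*^2/\tau$. Proposition \ref{prop:high} therefore gives
\begin{equation}\label{eq:ell}
\|\ell\|_{H^N_\chi}\le C_0\eta_*^2\e\tau^{-1+\delta}+C\e\tau^{-2+\delta},\qquad
\|\ell\|_{H^1_\chi}\lesssim\e\tau^{-2+\delta}.
\end{equation}

\subsection{The nonlinear transformation}

In this subsection $O(\cdot)$ refers to $\nn\cdot$. Put $\mathfrak e=\e\tau^{-1/2}(\mathfrak l+\e\tau^{-1/2})$. By \eqref{eq:B2},
\begin{equation}\label{eq:e}
\|\mathfrak e\|_{L^p(I_T)}\lesssim\e^2T^{-1+1/p},\qquad1\le p\le2 .
\end{equation}

\begin{proposition}\label{prop:NF}
There are $\tilde z_\pm,\tilde Z_a,\tilde Z_u$, differing from $z_\pm,Z_a,Z_u$ by $O(\e^2\tau^{-1/2})$, such that
\begin{gather}
(\p_\tau\mp i\eta+\tfrac1{2\tau})\tilde z_\pm=O(\mathfrak e),\qquad(\p_\tau+i\Omega)\tilde Z_a=\ell_a+O(\mathfrak e),\label{eq:NF1}\\
(\p_\tau+i\Omega)\tilde Z_u=\ell_u+\m F_0+F_1+F_2 .\label{eq:NF2}
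\end{gather}
Here $\nn{F_0}_{L^2_2}\lesssim\e^2\tau^{-1/2}$, $\nn{F_1}_{L^2_2}\lesssim\mathfrak e$, and
\[
\nn{F_2}+\|F_2\|_{L^\infty_\chi L^1_x}\lesssim\e^2\tau^{-1+3\delta}(\mathfrak s+\tau^{-1/2}).
\]
\end{proposition}

\begin{proof}
Let $V^c=\tau^{1/2}J_h^cu=-J^c_h\Omega^{-1}\im Z_u$. By \eqref{eq:F}, $\tau^{1/2}\mathcal F$ is a sum of three parts:
\begin{itemize}
\item[(a)] the term $-(J_h^c)^*\big(6\tau^{-1/2}K_h(V^c)^2+2\tau^{-1}(V^c)^3\big)$, in the equation for $Z_u$;
\item[(b)] $\tau^{-1/2}$ times the translate by $h$ of a localized quadratic expression in $\tau^{1/2}(Bq,\p h,\p q)$;
\item[(c)] a remainder which is $O(\e^2/\tau)$, in $L^2_2$ for the last component.
\end{itemize}
By Lemma \ref{lem:darboux}, $\sup_x\|V^c\|_{H^N_\chi}\lesssim\tau^{2\delta}\mathfrak s$. Therefore
\begin{equation}\label{eq:V2}
\nn{(V^c)^2}\lesssim\e\tau^{3\delta}\mathfrak s ,
\end{equation}
and the cubic term in (a) is of type $F_2$.

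By Proposition \ref{prop:high}, we may apply $\vartheta(\eta)$ to both arguments of every quadratic term. The errors are $O(\e^2\tau^{-3})$, and they are of type (c) or $F_2$. We then express the arguments through $z_\pm,Z,\bar Z$, using $\tau^{1/2}q_\tau=\re Z+O(\e/\tau)$. All quadratic terms now have the form $\tau^{-1/2}m_h[\cdot,\cdot]$ of Lemma \ref{lem:mult}.

\textbf{Step 1: Far from the wall.}
By \eqref{eq:far}, modulo terms of type (b), the quadratic term in (a) is a sum of terms $\tau^{-1/2}\kappa_{\pm,h}\,b[Z_u^{\iota_1},Z_u^{\iota_2}]$. Here $Z_u^+=Z_u$ and $Z_u^-=\bar Z_u$. The symbols $b$ and their derivatives are $O(\la\xi_1\ra^{-1}\la\xi_2\ra^{-1})$. Let $\mathcal C$ be the same sum, with each symbol divided by
\[
i\big(\Omega(\xi_1+\xi_2,\eta_1+\eta_2)-\iota_1\Omega(\xi_1,\eta_1)-\iota_2\Omega(\xi_2,\eta_2)\big).
\]
By the first case of Lemma \ref{lem:bilinear}(i), part (ii) of that lemma applies to the new symbols. The expression $(\p_\tau+i\Omega)\mathcal C$ equals the original sum plus the following terms.
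\begin{itemize}
\item The commutators $[\Omega(\eta_1+\eta_2),\kappa_{\pm,h}]$ give terms of type (b).
\item The variation of $h$ in $\tau$ and $\chi$ gives terms of type (c), by Lemma \ref{lem:mult}.
\item The $\tau$-derivatives of $\tau^{-1/2}$ and of $\eta_1,\eta_2$ give terms of type $F_2$.
\item One argument may be replaced by $(\p_\tau+i\Omega)Z_u$ or its conjugate. Parts (b) and (c) then give terms of type (c). Part (a) and $\ell_u$ give terms of type $F_2$, by \eqref{eq:V2} and \eqref{eq:ell}.
\end{itemize}
After subtracting $\mathcal C$ from $Z_u$, only quadratic terms of type (b) are left.

\textbf{Step 2: The threshold oscillator.}
Let $\beta=\int Z_u\rho_h\,dx$, and note that $\int\rho=1$. With $g=(1+\p_x)^{-1}Z_u$ we have $g_x=\m Z_u$ and
\[
Z_u=g(0)+g_x+\int_0^xg_x .
\]
The constant $g(0)$ cancels in $Z_u-\beta$, so
\begin{equation}\label{eq:beta}
\nn{Z_u-\beta}_{L^2_{-4}}\lesssim\mathfrak l .
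\end{equation}
Let $\Omega_0=(4+\eta^2\vartheta)^{1/2}$. On functions of $x$, $\Omega-\Omega_0=\xi^2/(\Omega+\Omega_0)$, which is $\m$ times a multiplier of order one. Lemma \ref{lem:mult} and \eqref{eq:system} thus give
\[
(\p_\tau+i\Omega_0)\beta=O(\mathfrak l+\e\tau^{-1/2}).
\]
We call $z_\pm,Z_a,\bar Z_a,\beta,\bar\beta$ the oscillators. Each oscillator $f$ satisfies
\begin{equation}\label{eq:osc}
f=O(\e),\qquad(\p_\tau+i\omega_f(\eta))f=O(\mathfrak l+\e\tau^{-1/2}),
\end{equation}
where $\omega_f(0)$ is $0$, $\pm\sqrt3$ or $\pm2$, respectively.

By \eqref{eq:beta}, replacing $Z_u$ by the constant $\beta$ in the terms of type (b) costs $O(\mathfrak e)$. These terms become bilinear in the oscillators. Constants are invariant under translation. So in the scalar equations the symbols $c(\eta_1,\eta_2)$ do not depend on $h$. In the equation for $Z_u$, the symbols are translates of Schwartz functions $H(x;\eta_1,\eta_2)$. We write
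\[
H=c\rho+\m\tilde H,\qquad c=\int H\,dx,
\]
with $\tilde H$ Schwartz. The second part is of type $\m F_0$. We regard the first part as an interaction with output $\beta$.

\textbf{Step 3: Absence of resonances.}
It remains to remove the terms $\tau^{-1/2}c[f,g]$ with output $o\in\{z_\pm,Z_a,\beta\}$.

The symmetry $\phi\mapsto-\phi(t,-x,y)$ acts by $(h,a,u)\mapsto(-h,a,-u(-x))$. All the operations above respect it, since it exchanges the terms with $\kappa_+$ and $\kappa_-$. It changes the signs of $z_\pm$ and $\beta$, and it fixes $Z_a$. Hence $c=0$ unless an even number of $o,f,g$ are of type $z$ or $\beta$.

Three numbers in $\{0,\pm\sqrt3,\pm2\}$ have sum zero only if one is zero and the other two are opposite. The corresponding types are $zzz$, $zaa$ and $z\beta\beta$. For all three, $c=0$. In the remaining cases the sum has modulus at least $2-\sqrt3$. For small $\eta_*$, the phase
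\[
\varphi=\omega_o(\eta_1+\eta_2)-\omega_f(\eta_1)-\omega_g(\eta_2)
\]
therefore satisfies $|\varphi|\ge1/10$ on the support of $c$.

Set $\mathcal C_o=\tau^{-1/2}\sum_{f,g}(c/i\varphi)[f,g]$. By \eqref{eq:osc},
\[
(\p_\tau+i\omega_o)\mathcal C_o=\tau^{-1/2}\sum_{f,g}c[f,g]+O(\mathfrak e).
\]
We define
\[
\tilde z_\pm=z_\pm-\mathcal C_{z_\pm},\qquad\tilde Z_a=Z_a-\mathcal C_{Z_a},\qquad\tilde Z_u=Z_u-\mathcal C-\rho_h\mathcal C_\beta .
\]
The term $(\Omega-\Omega_0)(\rho_h\mathcal C_\beta)$ is of type $\m F_0$. By Lemma \ref{lem:mult}, the term $[\p_\tau+i\Omega_0,\rho_h]\mathcal C_\beta$ is of type $F_1$. This proves \eqref{eq:NF1}--\eqref{eq:NF2}.
\end{proof}

\subsection{Refined bounds for $z_\pm$ and $Z$}

Let $\epsilon_2$ denote any quantity of the form
\[
\epsilon'+C_0\delta^{-1}\eta_*^2\e+C\tau_0^{-1/4}\e+C\e^2 .
\]
By our choice of parameters, $\epsilon_2/\e$ is as small as we wish.

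\begin{proposition}\label{prop:Z}
The last three components of $\w$ are bounded in $H^N_\chi$ by $\epsilon_2\tau^\delta$. The bounds \eqref{eq:B2} and \eqref{eq:B3} hold with $\epsilon_2$ in place of $\e$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Top order.}
Integrating \eqref{eq:NF1} with \eqref{eq:ell} and \eqref{eq:e} gives $\|(z_\pm,Z_a)\|_{H^N_\chi}\le\epsilon_2\tau^\delta$.

Next we apply \eqref{eq:strich} to \eqref{eq:NF2} for each $k$, up to time $2T$. We multiply by $\la k\ra^N$, take the $L^2_k$ norm, and use Minkowski's inequality on both sides. The term $F_0$ contributes $O(\e^2T^\delta)$. On a dyadic interval $I_{T'}$, the terms $F_1,F_2$ contribute $O(\e^2(T')^{-1/4+4\delta})$, by \eqref{eq:e} and \eqref{eq:B2}. This is summable. We place $\ell_u$ in $L^1L^2$ and use \eqref{eq:ell}.

This improves the bounds on $\|Z_u\|_{H^N_\chi}$, on $\mathfrak s$, and on the $H^N_\chi$ part of $\mathfrak l$. We recover the last three components of $\w$ from $z_\pm,Z$ with absolute constants. For the part $|\eta|\ge\eta_*$ of $\eta\tilde q$ we use Proposition \ref{prop:high}.

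\textbf{Step 2: The $L^\infty_\chi$ part of $\mathfrak l$.}
Here no factor $T^\delta$ may be lost. We rewrite \eqref{eq:NF2} as
\begin{equation}\label{eq:frozen}
(\p_\tau+iB)\tilde Z_u=\m F_0+F_1+F_2+\tilde\ell,\qquad\tilde\ell=\ell_u+i(B-\Omega)\tilde Z_u .
\end{equation}
We have $\|\tilde\ell\|_{H^1_\chi}\lesssim\e\tau^{-2+\delta}$. The propagator now acts pointwise in $\chi$. By \eqref{eq:kernel}, the Duhamel integral of $\m F_0$ is bounded in $L^\infty_\chi L^2_{-2}$ by
\begin{equation}\label{eq:forced}
C\e^2\int_{\tau_0}^\tau\la\tau-s\ra^{-3/2}s^{-1/2}ds\lesssim\e^2\tau^{-1/2}.
\end{equation}
The other terms have summable norms, and we apply \eqref{eq:strich} to them in $H^1_\chi$. Together, these bounds give $\|\m Z_u\|_{L^2(I_T)L^\infty_\chi L^2_{-2}}\le\epsilon_2$.

\textbf{Step 3: Local decay.}
By \eqref{eq:support}, $v=K-K_h$ for $|x|\ge\tau$. Since $u=(J^c_h)^*v$, we obtain
\[
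\nn{(\tau^{1/2}u,Z_u,\tilde Z_u)}_{L^2_1}\lesssim\e\tau .
\]
The inequality $\|g\|_{L^1}^2\lesssim\|g\|_{L^2}\|g\|_{L^2_1}$ then gives $\|\tilde\ell\|_{L^\infty_\chi L^1_x}\lesssim\e\tau^{-3/2+\delta}$. Similarly, $\|\tilde Z_u(\tau_0)\|_{L^\infty_\chi L^1_x}\le\epsilon'$. By \eqref{eq:frozen}, \eqref{eq:forced} and the $L^1\to L^\infty$ bound in \eqref{eq:kernel},
\begin{multline*}
\sup_\chi|\la Z_u,\rho\ra|\lesssim\e^2\tau^{-1/2}+\epsilon'\la\tau-\tau_0\ra^{-1/2}\\
+\int_{\tau_0}^\tau\la\tau-s\ra^{-1/2}\|F_1+F_2+\tilde\ell\|_{L^\infty_\chi L^1_x}\,ds .
\end{multline*}
We multiply by $\tau^{-1/2}$ and integrate over $I_T$. By \eqref{eq:e} with $p=1$, the result is $O(\epsilon'+\e\tau_0^{-1/4}+\e^2\log T)$. As in \eqref{eq:beta},
\[
\|Z_u\|_{L^2_{-4}}\le C_0\big(|\la Z_u,\rho\ra|+\|\m Z_u\|_{L^2_{-2}}\big).
\]
With Step 2, this improves \eqref{eq:B3}.
\end{proof}

\subsection{Refined bounds for $h$ and pointwise bounds}

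Multiply \eqref{eq:phi4} by $\phi_x$ and integrate in $x$. This gives conservation of momentum:
\[
\p_\sigma\la\phi_\sigma,\phi_x\ra=\p_\chi\la\phi_\chi,\phi_x\ra .
\]
Differentiating $\la v,K_h'\ra=0$, we find
\[
-\la\p_\pm\phi,\phi_x\ra=M\p_\pm h-j_\pm,\qquad j_\pm=\la\p_\pm v,v_x\ra-2\,\p_\pm h\,\la v_x,K_h'\ra .
\]
The wave equation for $h$ thus has the divergence form $2M\p_+\p_-h=\p_-j_++\p_+j_-$.

Let $\sigma_0=\log\tau_0$, and define
\[
g_\pm(\sigma,\chi)=\int_{\sigma_0}^\sigma j_\pm\big(s,\chi\mp(\sigma-s)\big)\,ds,
\]
so that $\p_\pm g_\pm=j_\pm$. Then
\begin{equation}\label{eq:transform}
\tilde h=h-\frac1{2M}(g_++g_-)\qquad\text{solves}\qquad\p_+\p_-\tilde h=0 .
\end{equation}
The data of $\tilde h$ at $\sigma_0$ are $(h,-M^{-1}\la\phi_\sigma,\phi_x\ra)$. They have size $\epsilon'$ and are supported in $|\chi|\le\sigma_0$.

\begin{proposition}\label{prop:h}
We have $\|h\|_{H^N_\chi}\le\epsilon_2\tau^\delta$, $\|\w\|_{L^\infty_\chi}\le\epsilon_2$, and
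\begin{equation}\label{eq:j}
|j_\pm|\lesssim\e^2e^{-|\chi|/4}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:B1}, $\nn{j_\pm}\lesssim\e^2$, so $\|g_\pm\|_{H^N_\chi}\lesssim\e^2\tau^\delta$. Also $\|\tilde h\|_{H^N_\chi}\le\epsilon'\log\tau$. This gives the first bound. Since $\p_\sigma g_\pm=j_\pm\mp\p_\chi g_\pm$, it also gives
\[
\mathfrak h:=|h_\sigma|+|h_\chi|^2+|h_{\chi\chi}|\lesssim\e\tau^{2\delta}.
\]

Now fix $\chi$, and let $\|\cdot\|$ be the $L^2_x$ norm. We keep the nonlinearity inside the energy, and set
\[
\mathcal E=\tau\Big(\tfrac12\|\phi_\tau\|^2+\tfrac12\la L_hv,v\ra+\int\big(2K_hv^3+\tfrac12v^4\big)dx\Big)+\tfrac12\la\phi_\tau,v\ra .
\]
The bracket equals $\frac12\int(\phi_\tau^2+\phi_x^2+(1-\phi^2)^2)\,dx-M$. Since $v\perp K_h'$, we have $\mathcal E\simeq\tau(\|\phi_\tau\|^2+\|v\|^2_{H^1_x})$. Using \eqref{eq:phi4} and $v_\tau=\phi_\tau+h_\tau K_h'$, we compute
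\begin{multline*}
\p_\tau\mathcal E=-\int\big(K_hv^3+\tfrac12v^4\big)dx+\tfrac12h_\tau\la\phi_\tau,K_h'\ra\\
+\frac1\tau\la\phi_\tau,\phi_{\chi\chi}-\tfrac12v\ra+\frac1{2\tau^2}\la\phi_{\chi\chi},v\ra .
\end{multline*}
As $\|\phi_{\chi\chi}\|\lesssim\mathfrak h+\e$, it follows that
\begin{equation}\label{eq:E}
|\p_\tau\mathcal E|\lesssim\tau^{-3/2}(\e+\mathfrak h)\,\mathcal E^{1/2}.
\end{equation}
We integrate from $\max(\tau_0,e^{|\chi|})$ and use \eqref{eq:support}. This gives
\[
\mathcal E^{1/2}\le\epsilon'\,\mathbf 1_{|\chi|\le\sigma_0}+C\e\max(\tau_0,e^{|\chi|})^{-1/4}.
\]
Since $|j_\pm|\lesssim\e\mathcal E^{1/2}$, we obtain \eqref{eq:j}. Hence $|g_\pm|\lesssim\e^2$ and $|h|\le\epsilon_2$.

The energy $\mathcal E$ controls $\tau^{1/2}(q,h_\tau,q_\tau)$, because $\phi_\tau=D\Phi(\q)\q_\tau$. The remaining components of $\w$ are $\tau^{-1/2}(h_\chi,q_\chi)$. They are $O(\e\tau^{-1/2+\delta})$ by \eqref{eq:B1}.
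\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Propositions \ref{prop:Z} and \ref{prop:h} improve \eqref{eq:B1}--\eqref{eq:B3}. The solution is smooth, and $\phi-K$ has compact support on each hyperboloid. So the norms involved are continuous in $\tau$, and the decomposition \eqref{eq:decomp} persists. Thus $\tau_1=\infty$. From now on, constants may depend on $\tau_0$ and $C_1$.

We interpolate on unit intervals between \eqref{eq:j} and $\|j_\pm\|_{C^3_\chi}\lesssim\epsilon^2\tau^\delta$. For $l\le2$, this gives
\[
|\p_\chi^lj_\pm|\lesssim\epsilon^2\tau^\delta e^{-|\chi|/12}\le\epsilon^2\tau_-^\delta e^{-|\chi|/13}.
\]
The function $\tau_-$ does not increase along backward null lines. So \eqref{eq:transform} yields $|\p_\pm h|+|h_{\chi\chi}|\lesssim\epsilon\tau_-^\delta$ on the support. This proves \eqref{eq:hdecay}, and it shows that $\mathfrak h\lesssim\epsilon(\tau e^{-|\chi|})^{2\delta}$.

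We integrate \eqref{eq:E} once more, starting from the edge of the support as in \cite{Zh}. We obtain $\mathcal E^{1/2}\lesssim\epsilon e^{-|\chi|/2}$. Since $t\le\tau e^{|\chi|}$, this proves \eqref{eq:vdecay}. The region $\tau\le\tau_0$ is covered by the local theory.
\end{proof}

\section{Scattering of the field $h$}\label{sec:scat}

\subsection{The radiated momentum}

\begin{lemma}\label{lem:momentum}
We can write
\[
j_\pm=p+\p_\pm r+O(\tau^{-1/5}),
\]
where $r=O(\tau^{-1/5})$ and $p$ is bounded, uniformly in $\chi$. Moreover, for each $\chi$, $p(\tau,\chi)$ has a limit $p_\infty(\chi)$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Let $V=\tau^{1/2}v$. The pair $(V,V_\tau)$ is bounded in $H^1_x\times L^2_x$, and
\[
j_\pm=\int V_\tau V_x\,dx+O(\tau^{-1/2+\delta}).
\]
Put $P=(3K_h^2-1)V^2+2\tau^{-1/2}K_hV^3+\frac12\tau^{-1}V^4$. By \eqref{eq:conj} and the bound $|\Box h|+|\p h|^2\lesssim1/\tau$,
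\[
V_{\tau\tau}-V_{xx}+\p_VP=O_{L^2_x}(\tau^{-2+\delta})+O(\tau^{-1/2}e^{-|x|}).
\]
Let $\alpha$ be smooth and nondecreasing, with $\alpha=0$ on $(-\infty,1]$ and $\alpha=1$ on $[2,\infty)$. Set $\alpha^\pm=\alpha(\pm x/\tau^{3/4})$ and
\[
p=\int(\alpha^++\alpha^-)V_\tau V_x\,dx .
\]

\textbf{Step 1: The outer region.}
Let $I=-\int(\alpha^+V_x+\frac12\alpha^+_xV)V_\tau\,dx$. Integration by parts gives
\[
\p_\tau I=\int\alpha_x^+V_x^2-\int\alpha_\tau^+V_xV_\tau+\int\alpha_x^+\big(\tfrac12V\p_VP-P\big)+O(\tau^{-7/4}).
\]
The quadratic part of $P$ cancels in the third integral, which is therefore $O(\tau^{-5/4})$. Since $|\alpha^+_\tau|\le2\tau^{-1/4}\alpha_x^+$, we also have
\[
|\alpha_\tau^+V_xV_\tau|\le\alpha_x^+V_x^2+\tau^{-1/2}\alpha_x^+V_\tau^2 .
\]
Hence $\p_\tau I\ge-C\tau^{-5/4}$. As $I$ is bounded, it converges, and so does $\int\alpha^+V_\tau V_x$. The same argument applies to $\alpha^-$ after reflection. Thus $p$ converges.

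\textbf{Step 2: The inner region.}
Let $\Xi=\int_0^x(1-\alpha^+-\alpha^-)$. Then $|\Xi|\le\min(|x|,2\tau^{3/4})$ and $|\Xi_\tau|\lesssim\tau^{-1/4}$. Put
\[
I_0=\int\Xi\,\big(\tfrac12V_\tau^2+\tfrac12V_x^2+P\big)\,dx .
\]
The explicit $\tau$-derivative of $P$ is $O(\tau^{-1/2}e^{-|x|}+\tau^{-3/2}V^2)$. The local energy identity thus gives
\[
\p_\tau I_0=-\int(1-\alpha^+-\alpha^-)V_\tau V_x\,dx+O(\tau^{-1/4}).
\]
Finally, $|I_0|+|\p_\chi I_0|\lesssim\tau^{3/4+\delta}$, so $\p_\tau I_0=\p_\pm(I_0/\tau)+O(\tau^{-1/4+\delta})$. We take $r=-I_0/\tau$.
\end{proof}

\subsection{Scattering for $h$}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Extend $j_\pm$ by zero to $\sigma<\sigma_0$. Then
\[
(g_++g_-)(\sigma,\chi)=\int_\R j_{\operatorname{sgn}(\chi-\chi')}\big(\sigma-|\chi-\chi'|,\chi'\big)\,d\chi' .
\]
By \eqref{eq:j}, the region $|\chi'|>n$ contributes $O(e^{-n/4})$. For $|\chi'|\le n$ we have $\sigma-|\chi-\chi'|\ge\log\tau_--n$. There we use Lemma \ref{lem:momentum}. The term $\p_\pm r$ is a derivative along the path of integration, so its contribution tends to zero as $\tau_-\to\infty$. The term $p$ converges by dominated convergence. Letting $n\to\infty$, we see that $g_++g_-$ has a limit as $\tau_-\to\infty$, uniformly in $\chi$. By \eqref{eq:j}, this limit is $O(\epsilon^2)$.

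For $\tau_-\ge\tau_0^2$, d'Alembert's formula and conservation of momentum give
\[
\tilde h=-\frac1{2M}\int\la\phi_\sigma,\phi_x\ra\,d\chi=-\frac38\iint f_1\,(K'+\p_xf_0)\,dx\,dy .
\]
By \eqref{eq:transform}, $h$ therefore tends to a constant $h_\infty$ as $\tau_-\to\infty$, and \eqref{eq:shift} holds.

Next consider a line $t-y=\text{const}$, in the region where $\chi\ge0$, $\tau\ge\tau_0$ and $t+y\ge\tau_0^2$. Along it, $\tilde h$ is constant. By \eqref{eq:j}, both $g_-$ and the future variation of $g_+$ are $O(e^{-\chi/4})$. So $h$ has a limit $h_+(t-y)$ along this line, and
\[
|h(t,y)-h_+(t-y)|\lesssim e^{-\chi/4}.
\]
The function $h_+$ is continuous, vanishes on $(-\infty,1]$, and tends to $h_\infty$. We define $h_-$ symmetrically.

Now let $y\ge0$ and $t\to\infty$. Then $h_-(t+y)\to h_\infty$ uniformly. For $\chi\ge n$, the difference $h-h_+(t-y)$ is $O(e^{-n/4})$. For $0\le\chi\le n$, we have $\tau_-\to\infty$, so both terms tend to $h_\infty$. For $y\ge t-1$ both vanish. The case $y\le0$ is symmetric, and \eqref{eq:scatter} follows.
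\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:darboux}]
Let $D_j=\p_x+jK$. Using $K'=1-K^2$, one checks that
\[
L=D_2^*D_2,\qquad D_2D_2^*=D_1^*D_1+3,\qquad D_1D_1^*=1-\p_x^2 .
\]
Put $\mathcal D=D_1D_2$. Then $J^c=\mathcal D^*\Pi$ and
\[
\mathcal DL=(4-\p_x^2)\mathcal D,\qquad\mathcal D\mathcal D^*=\Pi^{-2}.
\]
So $J^c$ is an isometry onto $(\ker\mathcal D)^\perp$, and it intertwines $4-\p_x^2$ with $L$. The kernel of $\mathcal D$ is spanned by $Y_0$ and $Y$, with $LY_0=0$ and $LY=3Y$. Both $\U$ and $\U^*$ have order zero, which gives the case $s=1$. Finally, the symbol of each $\p_x^l\Pi$, $l\le2$, is a constant plus an $H^1$ function.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:linear}]
We may assume $T=\tau-s\ge1$. Let $\varphi(\xi)=\int_s^\tau\omega$. Then $\varphi''\simeq T\la\xi\ra^{-3}$ and $\varphi'=\xi\int_s^\tau\omega^{-1}$. By van der Corput's lemma, the frequencies $\la\xi\ra\simeq2^j$ contribute $O(T^{-1/2}2^{-j/2})$ to the kernel of $B^{-2}S$. This gives the $L^1\to L^\infty$ bound.

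The derivative $\varphi'$ is monotone, and $|\varphi'|\gtrsim T$ for $|\xi|\ge1$. So the same lemma gives
\[
\Big|\int e^{-i\varphi}b\,d\xi\Big|\lesssim T^{-1/2}\|b\|_{W^{1,1}} .
\]
Taking $b=\hat f\,\overline{\hat g}$ proves the weighted bound for $S$. The symbol of $\m$ equals $T^{-1}\varphi'$ times a function which is bounded with its derivatives. One integration by parts therefore proves the bound for $\m S$.

Now apply the $TT^*$ argument with \eqref{eq:kernel}, using the Hardy--Littlewood--Sobolev and Young inequalities. For free solutions, it bounds
\[
\|B^{-1}f\|_{L^4L^\infty}+\|f\|_{L^4L^2_{-2}}+\|\m f\|_{L^2L^2_{-2}}+\|\m^*f\|_{L^2L^2_{-2}}
\]
by the $L^2$ norm of the data. Note also that $\omega^{-1}B$ is uniformly bounded on $L^\infty$.

The Christ--Kiselev lemma \cite{CK} states that if an integral operator in time is bounded from $L^p$ to $L^q$ with $p<q$, then so is its restriction to $s<\tau$. With duality, it gives the first two norms in \eqref{eq:strich}. For the third norm, we treat $F_0,F_1$ by the last bound in \eqref{eq:kernel} and Young's inequality, and $F_2$ by Minkowski's inequality.
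\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bilinear}]
(i) Write $\xi_j=m_j\sinh\theta_j$. Then
\[
(\omega_1+\iota\omega_2)^2-\omega_3^2=m_1^2+m_2^2-m_3^2+2\iota m_1m_2\cosh(\theta_1-\iota\theta_2).
\]
In both cases of the lemma, the modulus of the right side is comparable to
\[
m_1^2\cosh(\theta_1-\iota\theta_2)\gtrsim m_1^2\,\frac{\max(\omega_1,\omega_2)}{\min(\omega_1,\omega_2)} .
\]
The function to be estimated is the quotient of $\omega_1+\iota\omega_2-\iota'\omega_3$ by this right side. The numerator is $O(\max(\omega_1,\omega_2))$, which gives the bound. Derivatives of $\theta_j$ of positive order are $O(1)$, and those of $\omega_j$ are $O(\omega_j)$. So differentiation preserves the bound.

(ii) Since $\la\xi_1\ra^{-1}\in L^2$, Young's inequality shows that the operator $\mathcal B$ with symbol $b$ maps $L^2\times L^2$ to $L^2$. Multiplying its kernel by $\la x-x_1\ra^{2n}\la x-x_2\ra^{2n}$ amounts to differentiating $b$, so the product is again bounded. On a unit cube, we divide by this factor and expand a smooth extension of its reciprocal in a Fourier series. Writing $\mathbf 1_l$ for the indicator of $[l,l+1]$, we obtain, for every $n$,
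\[
\|\mathbf 1_l\,\mathcal B(\mathbf 1_{l_1}f,\mathbf 1_{l_2}g)\|_{L^2}\lesssim\la l-l_1\ra^{-2n}\la l-l_2\ra^{-2n}\|\mathbf 1_{l_1}f\|_{L^2}\|\mathbf 1_{l_2}g\|_{L^2}.
\]
Both claims follow by summation.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al89} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989).
\bibitem{Al01} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001).
\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, Publ. Math. IH\'ES 122 (2015).
\bibitem{BJQU} J. J. Blanco-Pillado, D. Jim\'enez-Aguilar, J. M. Queiruga and J. Urrestilla, The dynamics of domain wall strings, arXiv:2209.12945.
\bibitem{Bo} J.-M. Bony, Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires, Ann. Sci. \'Ec. Norm. Sup\'er. 14 (1981).
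\bibitem{CDKP} G. Chen, G. Y. Diebou, A. Kairzhan and F. Pusateri, Global dynamics for the 1d quartic Klein--Gordon equation with an internal mode, arXiv:2610.06456.
\bibitem{CLY} G. Chen, Y. Li and Z. Yang, Asymptotic stability of moving kinks with an internal mode, arXiv:2611.13279.
\bibitem{CL} G. Chen and J. L\"uhrmann, Asymptotic stability of the sine-Gordon kink, preprint (2024).
\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).
\bibitem{Cu} S. Cuccagna, On asymptotic stability in 3D of kinks for the $\phi^4$ model, Trans. Amer. Math. Soc. 360 (2008), 2581--2614.
\bibitem{De} J.-M. Delort, Existence globale et comportement asymptotique pour l'\'equation de Klein--Gordon quasi lin\'eaire \`a donn\'ees petites en dimension 1, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).
\bibitem{DM} J.-M. Delort and N. Masmoudi, Long-time dispersive estimates for perturbations of a kink solution of one-dimensional cubic wave equations, Mem. Eur. Math. Soc. 1 (2022).
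\bibitem{DGL} S. Dong, Z. Guo and K. Li, Scattering for the Klein--Gordon--Zakharov system in two dimensions, arXiv:2508.07154.
\bibitem{HPW} D. Henry, J. Perez and W. Wreszinski, Stability theory for solitary-wave solutions of scalar field equations, Comm. Math. Phys. 85 (1982).
\bibitem{Kl} S. Klainerman, Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions, Comm. Pure Appl. Math. 38 (1985).
\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space, J. Amer. Math. Soc. 30 (2017), 769--798.
\bibitem{KMMV} M. Kowalczyk, Y. Martel, C. Mu\~noz and H. Van Den Bosch, A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models, Ann. PDE 7 (2021).
\bibitem{LS} J. L\"uhrmann and W. Schlag, Asymptotic stability of the sine-Gordon kink under odd perturbations, Duke Math. J. 172 (2023).
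\bibitem{Sh} J. Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, Comm. Pure Appl. Math. 38 (1985).
\bibitem{Zh} J. Zhao, Global existence for a 1D wave--Klein--Gordon system with null coupling, arXiv:2611.41611.
\end{thebibliography}

\end{document}
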